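# Curved Morita deformations form the formal moduli problem of the Hochschild complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lehmann proved that first-order curved Morita deformations of a dg algebra are classified by $HH^2$. He expected that curved deformations over all artinian dg algebras form a formal moduli problem controlled by the whole Hochschild complex. We prove this for every small dg category over every field. We also extend Toën's description of mapping spaces by bimodules to weakly curved categories, and compare curved and uncurved deformations.

## 1. Introduction

Let $A$ be a small dg category over a field $k$, with Hochschild complex $C(A)$.

### Previous results

Keller and Lowen [KL] showed that the natural map $\nu$ from first-order Morita deformations to $HH^2(A)$ need not be bijective. Lurie [Lu1, §5.3] showed that the deformation functor of a linear category maps, with discrete homotopy fibres, to a formal moduli problem determined by its Hochschild complex. That problem is defined by an abstract completion, which [BKP] describes as a substitute for the space of curved deformations.

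Concrete descriptions are known under additional assumptions: for formal deformations under boundedness hypotheses [LV, BKP], and for deformations of categories together with a bounded or complete t-structure [GLSV, I1, I2].

For arbitrary dg algebras, Lehmann [Le] proved that $\nu$ becomes a bijection when curved algebras and curved bimodules are allowed. Lehmann and Lowen [LL] gave a categorical counterpart, also at first order. The theorem of [Le] concerns one base, $k[\varepsilon]$, and only the set of equivalence classes. That paper leaves two problems open:

* to construct the full groupoid of curved deformations over any local artinian dg algebra, and show that it is a formal moduli problem controlled by $C(A)$ [Le, §1];
* to extend Toën's Morita theory [To] to curved categories [Le, Remark in §2.3].

We solve both. To my knowledge, neither has been solved before.

### Results

A *base* is a graded-commutative dg ring $R$ with a surjection $R\to k$ whose kernel $\mathfrak m$ is nilpotent, with each $\mathfrak m^j/\mathfrak m^{j+1}$ finite-dimensional. It need not be a $k$-algebra: $\mathbb Z/p^n$ is allowed. Let $\mathrm{Art}_k$ be the category of bases that are $k$-algebras concentrated in cohomological degrees $\le0$. A surjection $R'\to R$ with kernel $I$ is *small* if $\mathfrak m'I=0$. An overline denotes the underived reduction $-\otimes_Rk$.

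Let $\mathrm{Cdg}(R)$ be the category of small curved dg (cdg) categories over $R$ whose Hom modules are graded free and whose curvature vanishes modulo $\mathfrak m$. Morphisms are strict functors. Let $W_R$ consist of the functors whose reduction is a Morita equivalence. Form the $\infty$-categorical localization and the homotopy fibre
$$\mathbf{Mor}(R)=\mathrm{Cdg}(R)[W_R^{-1}],\qquad \mathbf{cDef}_A(R)=\operatorname{hofib}_A\big(\mathbf{Mor}(R)^\simeq\to\mathbf{Mor}(k)^\simeq\big).$$
Here $\mathbf{Mor}(k)$ is the usual Morita $\infty$-category of dg categories, and $\simeq$ denotes the maximal $\infty$-groupoid.

Let $A\langle n\rangle$ be the tensor product of $A$ with the linearized poset $[n]$, and put
$$\mathfrak g_n=C(A\langle n\rangle)[1]=\prod_{r\ge0}\ \prod_{0\le i_0\le\dots\le i_r\le n}C^{(r)}(A)[1],$$
where $C^{(r)}$ denotes cochains of arity $r$. Reindexing makes $\mathfrak g_\bullet$ simplicial, compatibly with the differential and Gerstenhaber's product $\circ$. Write $\mathrm{MC}$ for the set of degree one solutions of $d\mu+\mu\circ\mu=0$. Two solutions are *gauge equivalent* if the curved $A_\infty$-structures they define are related by a curved $A_\infty$-isomorphism reducing to the identity.

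**Theorem A.** *Let $A$ be any small dg category over any field $k$.*

1. *Naturally in $R\in\mathrm{Art}_k$, we have $\mathbf{cDef}_A(R)\simeq \mathrm{MC}(\mathfrak m\otimes\mathfrak g_\bullet)$. In characteristic zero this is naturally equivalent to Hinich's space $\mathrm{MC}(\mathfrak m\otimes\Omega_\bullet\otimes C(A)[1])$, where $\Omega_n$ denotes polynomial forms on $\Delta^n$.*
2. *The functor $\mathbf{cDef}_A$ is a formal moduli problem on $\mathrm{Art}_k$: it sends $k$ to a point, quasi-isomorphisms to equivalences, and pullbacks along surjections to homotopy pullbacks.*
3. *Let $R'\to R$ be a small surjection of arbitrary bases, with kernel $I$. A point of $\mathbf{cDef}_A(R)$ lifts if and only if an obstruction in $H^3(I\otimes C(A))$ vanishes. The space of lifts, based at any lift, has $\pi_i\cong H^{2-i}(I\otimes C(A))$. In particular,*
$$\pi_i\,\mathbf{cDef}_A(k\oplus k[m])\cong HH^{m+2-i}(A).$$
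4. *For $R\in\mathrm{Art}_k$, we have $\pi_0\mathbf{cDef}_A(R)\cong\mathrm{MC}(\mathfrak m\otimes C(A)[1])/\text{gauge}$. If $A$ is a dg algebra, this is the set of curved Morita deformations defined as in [Le], with $R$ in place of $k[\varepsilon]$. For $R=k[\varepsilon]$ the bijection is $\nu$.*

Lehmann's theorem is the case $i=m=0$ for dg algebras.

A bimodule $X$ over $k$ is *right perfect* if every $X(x,-)$ is perfect. For $\mathcal A,\mathcal B\in\mathrm{Cdg}(R)$, let $\mathcal M(\mathcal A,\mathcal B)$ be the category of graded $R$-free cdg bimodules with right perfect reduction. Its morphisms are the closed degree zero maps whose reduction is a quasi-isomorphism.

**Theorem B.** *For every base $R$, the space $\operatorname{Map}_{\mathbf{Mor}(R)}(\mathcal A,\mathcal B)$ is weakly equivalent to the nerve of $\mathcal M(\mathcal A,\mathcal B)$. A bimodule is an equivalence in $\mathbf{Mor}(R)$ exactly when its reduction is a Morita bimodule.*

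Let $\mathbf{Mor}^u(R)$ be the usual Morita $\infty$-category of uncurved dg $R$-categories. Define $\mathbf{Def}_A(R)$ from it in the same way, using derived reduction.

**Theorem C.** *On mapping spaces, $\mathbf{Mor}^u(R)\to\mathbf{Mor}(R)$ is the inclusion of the components of bimodules that are h-projective over $R$. Consequently $\mathbf{Def}_A(R)\to\mathbf{cDef}_A(R)$ is injective on $\pi_1$ and bijective on $\pi_i$ for $i\ge2$, at every base point.*

### Method and credit

We construct a quasi-category $S(R)$ whose simplices are upper triangular curved $A_\infty$-categories. Its fibres over $S(k)$ are Maurer–Cartan spaces. We then prove $S(R)\simeq\mathbf{Mor}(R)$ by assigning to each simplex a strict cdg category of modules.

Lemma 1 extends Keller's arrow-category argument [Ke1], used in [KL, Le], to all horns. Encoding composable bimodules as simplices is familiar from higher Morita categories [Ha]. Modules with unconstrained curvature and the curved Yoneda embedding come from [PP, DL]; Lehmann used them to rectify a single algebra.

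## 2. Conventions

We use Koszul signs, and $|sa|=|a|-1$. Large simplicial sets are taken in a larger universe.

All Hom modules and all values of modules over $R$ are graded free with a chosen basis. Maps need not preserve bases. The bases make base change strictly functorial.

Products of free graded $R$-modules are free and commute with reduction. Indeed, over the underlying graded ring, $k$ has a resolution by finitely generated free modules, so $\operatorname{Tor}(k,-)$ commutes with products. A module with vanishing $\operatorname{Tor}_1$ is free because $\mathfrak m$ is nilpotent.

We compose in matrix order, $\mathcal B(x,y)\otimes\mathcal B(y,z)\to\mathcal B(x,z)$. A cdg category is unital and has a degree one derivation $d$ compatible with $d_R$. It has curvature elements $c_x$ of degree two, with $dc_x=0$ and $d^2a=c_xa-ac_y$. The last identity is also imposed on cdg bimodules. Strict functors preserve all this structure.

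For a graded quiver $\mathcal B$ and a *string* of objects $\mathbf x=(x_0,\dots,x_r)$, $r\ge0$, put
$$V(\mathbf x)=s\mathcal B(x_0,x_1)\otimes_R\dots\otimes_R s\mathcal B(x_{r-1},x_r),$$
$$T\mathcal B=\bigoplus_{\mathbf x}V(\mathbf x),\qquad \mathfrak g(\mathcal B)=\prod_{\mathbf x}\operatorname{Hom}_R\big(V(\mathbf x),s\mathcal B(x_0,x_r)\big).$$
We identify $\mathfrak g(\mathcal B)$ with the $R$-linear coderivations of $T\mathcal B$.

A *prestructure* $b$ is a degree one coderivation satisfying the Leibniz rule for $d_R$. Its components $b_r$, $r\ge0$, may take arbitrary values of the right degree on basis elements. Its square is $R$-linear and is denoted $b\circ b$. We have
$$[b,b\circ b]=0,\qquad [b,[b,f]]=[b\circ b,f],\qquad (b+f)\circ(b+f)=b\circ b+[b,f]+f\circ f,\tag{1}$$
the last for $|f|=1$.

An *$A_\infty$-category over $R$* is a quiver with a prestructure such that $b\circ b=0$, $\bar b_0=0$, and the reduction is cohomologically unital. No unit condition is imposed over $R$. A cdg category gives one by
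$$b_0=-sc,\qquad b_1(sa)=-s\,da,\qquad b_2(sa,sa')=(-1)^{|a|}s(aa').$$

An *$A_\infty$-bimodule* $X$ is a square-zero coderivation of the bicomodule $T\mathcal A\otimes sX\otimes T\mathcal B$, with cohomologically unital reduction. Morphisms are closed bicomodule maps. The cotensor product gives the bar tensor product $X\boxtimes Y=X\otimes T\mathcal B\otimes Y$.

Over the field $k$ we use the following standard facts about cohomologically unital categories, modules and bimodules [LH, Se, Sh, Ke2]. Write $h_x=\mathcal B(x,-)$.

* **(F1)** Quasi-isomorphisms of modules or bimodules are homotopy equivalences. The homotopy categories are triangulated, and for dg categories they are the usual derived categories. Every module is quasi-isomorphic to a module structure on its cohomology.
* **(F2)** The Yoneda map $M(x)\to\operatorname{Hom}_{\mathcal B}(h_x,M)$ is a quasi-isomorphism. So are the action maps $M\boxtimes\mathcal B\to M$ and $\mathcal B\boxtimes N\to N$. For dg modules, $\boxtimes$ is the derived tensor product.
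* **(F3)** A bimodule $X$ is invertible for $\boxtimes$ if and only if $x\mapsto X(x,-)$ is cohomologically fully faithful and its image thickly generates the perfect modules. Such an $X$ is called *Morita*.

## 3. A quasi-category of curved bimodules

An *$[n]$-category* is an $A_\infty$-category $\mathcal B$ whose objects are divided into levels $O_0,\dots,O_n$, with $\mathcal B(x,y)=0$ when $x$ has higher level than $y$. We only consider strings with weakly increasing levels. The *support* of a string is the set of levels it meets.

Write $\mathcal B_i$ for the category at level $i$ and $\mathcal B_{ij}$ for the bimodule between levels $i\le j$. For $i<j<l$, the equation $b\circ b=0$ on strings with support $\{i,j,l\}$ says exactly that the operations on these strings form a bimodule morphism
$$\mu_{ijl}:\mathcal B_{ij}\boxtimes\mathcal B_{jl}\to\mathcal B_{il}.$$
Call $\mathcal B$ *admissible* if all $\bar{\mathcal B}_{ij}$ are right perfect and all $\bar\mu_{ijl}$ are quasi-isomorphisms.

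For $\theta:[m]\to[n]$, let $\theta^*\mathcal B$ have levels $O_{\theta(0)},\dots,O_{\theta(m)}$, with Hom modules and operations copied from $\mathcal B$ on weakly increasing strings. This preserves admissibility; for repeated indices use (F2). So admissible $[n]$-categories form a simplicial set $S(R)$, functorially in $R$.

Let $S^\circ(R)\subset S(R)$ consist of the simplices with all $\bar{\mathcal B}_{ij}$ Morita. Write $\mathcal B\langle n\rangle$ for the degenerate $n$-simplex on a vertex $\mathcal B$.

Let $K_i\subset\mathfrak g(\mathcal B)$ consist of the cochains that vanish unless the support contains $[n]\setminus\{i\}$. These are the cochains restricting to zero on the horn $\Lambda^n_i$. They form a two-sided ideal for $\circ$. Moreover,
$$K_i\circ K_i=0\quad\text{if }n\ge3.\tag{2}$$
Indeed, in a nonzero term of $f\circ g$, the cochain $g$ is evaluated on a block meeting all levels other than $i$. There are at least three such levels. The cochain $f$ is evaluated on the string with the interior of this block removed, which misses the middle ones.

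**Lemma 1.** *Work over $k$, with $n\ge1$. Let $b$ be a prestructure that either defines an $n$-simplex of $S(k)$, or, with $n\ge3$, restricts to a horn $\Lambda^n_i\to S(k)$. If $i=0$, assume that $\mathcal B_{01}$ is Morita. If $i=n$, assume that $\mathcal B_{n-1,n}$ is Morita. Then $(K_i,[b,-])$ is an acyclic complex.*

*Proof.* In the horn case $b\circ b\in K_i$, so the differential squares to zero by (1) and (2).

Define the weight of a string as the number of its entries outside level $i$. Since $b_0=0$, the value of $[b,f]$ on a string involves only values of $f$ on subsequences of that string. Weight therefore gives a complete decreasing filtration of $K_i$. The associated graded differential keeps the terms in which every deleted entry has level $i$. It suffices to prove that this differential is acyclic.

*Case $0<i<n$.* Write a string as $(\mathbf u,\mathbf y,\mathbf v)$, where $\mathbf y$ is the possibly empty part at level $i$. Let $u'\in O_{i-1}$ be the last entry of $\mathbf u$, and $v\in O_{i+1}$ the first entry of $\mathbf v$. The associated graded is a product, over $\mathbf u$ and $\mathbf v$, of complexes of linear maps out of $V(\mathbf u)\otimes Q\otimes V(\mathbf v)$. Here
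$$Q=\bigoplus_{\mathbf y}V(u',\mathbf y,v)$$
has the bar differential. Up to shift, $Q$ is the cone of $\mu_{i-1,i,i+1}$ at $(u',v)$, so it is acyclic.

*Case $i=n$.* Write a string as $(\mathbf u,\mathbf y)$, where $\mathbf u$ runs from $u\in O_0$ to $u'\in O_{n-1}$. The associated graded is a product of complexes $\operatorname{Hom}_k(V(\mathbf u),Q')$. Up to shift, $Q'$ is the cone of the action map
$$\mathcal B(u,u')\to\operatorname{Hom}_{\mathcal B_n}\big(\mathcal B_{n-1,n}(u',-),\mathcal B_{0n}(u,-)\big).\tag{3}$$
The source of (3) accounts for empty $\mathbf y$, and the target for nonempty $\mathbf y$.

Put $M=\mathcal B_{0,n-1}(u,-)$. By (F2), on cohomology (3) is the action of the functor $-\boxtimes\mathcal B_{n-1,n}$ on morphisms $h_{u'}\to M$, followed by composition with $M\boxtimes\mathcal B_{n-1,n}\to\mathcal B_{0n}(u,-)$. The functor is an equivalence, and the last map is a quasi-isomorphism. Hence $Q'$ is acyclic.

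The case $i=0$ is the mirror image, using left modules. Every triangle used above contains $i$, so it belongs to the horn when $n\ge3$. ∎

**Proposition 2.**

1. *For a surjection of bases $R'\to R$, the map $S(R')\to S(R)$ is an inner fibration and $S^\circ(R')\to S^\circ(R)$ is a Kan fibration. For a small surjection with acyclic kernel, both are trivial fibrations.*
2. *$S(R)$ is a quasi-category, and its maximal Kan complex is $S^\circ(R)$.*

*Proof.* (1) Every surjection is a finite composite of small ones, so assume that it is small, with kernel $I$. Given a simplex $\mathcal B$ over $R$ and a lift of a horn, lift the remaining structure constants arbitrarily. The resulting prestructure $b'$ satisfies
$$b'\circ b'\in I\otimes_kK_i(\bar{\mathcal B}).$$
By (1), this element is a cocycle, and replacing $b'$ by $b'+f$ with $f\in (I\otimes K_i)^1$ changes it by the differential of $f$. By Lemma 1 we can make it zero. The remaining conditions on a simplex concern only its reduction.

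If $I$ is acyclic, the same argument works for $\partial\Delta^n\subset\Delta^n$, $n\ge0$, because $I$ tensored with any complex is acyclic.

(2) By part (1), it suffices to fill horns over $k$: inner horns in $S(k)$ and all horns in $S^\circ(k)$.

For $n=1$, use a degenerate edge. For $\Lambda^2_1$, take $\mathcal B_{02}=\mathcal B_{01}\boxtimes\mathcal B_{12}$ and $\mu=\mathrm{id}$. For $\Lambda^2_0$, take $\mathcal B_{12}=\mathcal B_{01}^{-1}\boxtimes\mathcal B_{02}$ and obtain $\mu$ from (F1). The horn $\Lambda^2_2$ is symmetric.

For $n\ge3$, extend the given operations by zero to a prestructure $b$. By Lemma 1, the cocycle $b\circ b\in K_i$ equals $-[b,f]$ for some $f\in K_i$. By (1) and (2), $b+f$ squares to zero.

If $n\ge4$, all triangles lie in the horn, so the filler is admissible. If $n=3$, the operations with full support give a homotopy
$$\mu_{023}(\mu_{012}\boxtimes1)\simeq\mu_{013}(1\boxtimes\mu_{123}).$$
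Three of these four maps $\mu$ are quasi-isomorphisms, hence so is the fourth. For outer horns this uses the invertibility of $\mathcal B_{01}$ or $\mathcal B_{23}$.

Thus $S(R)$ is a quasi-category and $S^\circ(R)$ is a Kan complex. An invertible edge of $S(R)$ has a reduction that is invertible for $\boxtimes$, so it lies in $S^\circ(R)$. ∎

## 4. Rectification

A chain $\mathcal A_0\to\dots\to\mathcal A_n$ in $\mathrm{Cdg}(R)$, with composites $F_{ij}$, has a *cograph*. This is the cdg category with levels $\operatorname{Ob}\mathcal A_i$ and Hom modules $\mathcal A_j(F_{ij}x,y)$ for $i\le j$. It is admissible by (F2). We obtain a map
$$\iota:N\mathrm{Cdg}(R)\to S(R),$$
strictly natural in $R$, which sends $W_R$ into $S^\circ(R)$.

**Theorem 3.** *The map $\iota$ induces an equivalence $\mathbf{Mor}(R)\simeq S(R)$.*

We construct an inverse using modules.

### Premodules and joins

A *premodule* over an $A_\infty$-category $\mathcal C$ is a family $M(x)$ with a degree one coderivation $D_M$ of the comodule $sM\otimes T\mathcal C$, compatible with $b$. We require only that its reduction be a cohomologically unital module.

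Let $\mathrm P(\mathcal C)(M,N)=\operatorname{Hom}(N,M)$ consist of the $R$-linear comodule maps $sN\otimes T\mathcal C\to sM\otimes T\mathcal C$. Put
$$df=D_Mf-(-1)^{|f|}fD_N,\qquad c_M=D_M^2.$$
Since $b\circ b=0$, the operator $D_M^2$ is a comodule map. So $\mathrm P(\mathcal C)$ is a cdg category. Its Hom modules are products of free modules. They are therefore free, and they reduce to the Hom complexes of the reduced modules. In particular $\bar c_M=0$. Choose bases for them.

Given a strict functor $\rho:\mathcal E\to\mathrm P(\mathcal C)$, the *join* $\mathcal E\star\mathcal C$ contains $\mathcal E$ and $\mathcal C$. Its Hom module at $(e,y)$ is $\rho(e)(y)$, and at $(y,e)$ it is zero. For $w\in s\rho(e)\otimes T\mathcal C$ set
$$b(w)=\pi Dw,\qquad b(sf\otimes w)=\pi\rho(f)w,$$
where $\pi$ projects to the cogenerators. On mixed words with two or more letters from $\mathcal E$, set $b=0$.

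On mixed words with zero, one and two letters from $\mathcal E$, the equation $b\circ b=0$ reads respectively
$$D^2=\rho(c),\qquad D\rho(f)-(-1)^{|f|}\rho(f)D=\rho(df),\qquad \rho(f)\rho(g)=\rho(fg).$$
With more letters every term vanishes. So the join is an $A_\infty$-category over $R$.

### The strict category attached to a simplex

Let $\mathcal B\in S(R)_n$. Call a module $M$ over $\bar{\mathcal B}$ *cartesian* if each restriction $M_i$ to $\bar{\mathcal B}_i$ is perfect and each action map $M_i\boxtimes\bar{\mathcal B}_{ij}\to M_j$ is a quasi-isomorphism.

Let $E(\mathcal B_j)$ be the union of $\mathbb N$ and the chosen bases of all Hom modules of $\mathcal B_j$. Define $\Gamma\mathcal B\subset\mathrm P(\mathcal B)$ as the full subcategory of premodules $M$ such that:

* $\bar M$ is cartesian;
* for $y\in O_j$, the basis of $M(y)$ is a subset of $E(\mathcal B_j)$, with arbitrary degrees.

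The second condition makes $\Gamma\mathcal B$ small. Copying components defines strict functors $\theta^*:\Gamma\mathcal B\to\Gamma\theta^*\mathcal B$. Hence we have a functor on the opposite of the category of simplices,
$$\Gamma:(\Delta/S(R))^{op}\to\mathrm{Cdg}(R).$$

**Lemma 4.** *The functor $M\mapsto\bar M_0$, from $\overline{\Gamma\mathcal B}$ to $\bar{\mathcal B}_0$-modules, is cohomologically fully faithful. Its image thickly generates the perfect modules. In particular, $\theta^*\in W_R$ whenever $\theta(0)=0$.*

*Proof.* For a cartesian module $M$, the action map $M_0\boxtimes_{\bar{\mathcal B}_0}\bar{\mathcal B}\to M$ is a quasi-isomorphism. Since $M_0$ is perfect, $M$ lies in the thick subcategory generated by the $h_x$ with $x\in O_0$.

The restriction map $\operatorname{Hom}(M,N)\to\operatorname{Hom}(M_0,N_0)$ is a quasi-isomorphism for these $h_x$, since both sides compute $N(x)$. It is therefore a quasi-isomorphism for all cartesian $M$.

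Each $h_x$ with $x\in O_0$ is cartesian by admissibility. Its restriction to level $j$ is perfect, so $\dim H(h_x(y))\le|E(\mathcal B_j)|$ for $y\in O_j$. Transfer its module structure to its cohomology, and lift the structure constants arbitrarily to $R$. This gives an object of $\Gamma\mathcal B$ with reduction quasi-isomorphic to $h_x$, which proves generation. ∎

### Proof of Theorem 3

We use Joyal's delocalization theorem [St, Theorem 1.3], in its opposite form. For every simplicial set $Z$, the initial vertex map
$$p_Z:N(\Delta/Z)^{op}\to Z$$
is a localization at the operators $\theta$ with $\theta(0)=0$. Write $p$ and $p'$ for this map when $Z=S(R)$ and $Z=N\mathrm{Cdg}(R)$ respectively. Write $\iota_*$ for the functor induced by $\iota$ on simplices, so that $p\iota_*=\iota p'$.

*Step 1: there is a natural equivalence $\iota\Gamma\Rightarrow p$.*

An $m$-simplex of $N(\Delta/S(R))^{op}\times\Delta^1$ consists of a chain $\sigma_0\to\dots\to\sigma_m$, with $\sigma_j=\theta_{ij}^*\sigma_i$, and a cut $-1\le t\le m$. The indices $\le t$ lie over $0\in\Delta^1$. The simplex $p(\sigma_\bullet)$ is the pullback of $\sigma_0$ along $j\mapsto\theta_{0j}(0)$.

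Let $\mathcal C$ be the part of $p(\sigma_\bullet)$ in levels $>t$. Let $\mathcal E$ be the cograph of $\Gamma\sigma_0\to\dots\to\Gamma\sigma_t$. For each $i\le t$, the category $\mathcal C$ is a pullback of $\sigma_i$. Restriction of premodules thus gives a strict functor $\mathcal E\to\mathrm P(\mathcal C)$. Assign to $(\sigma_\bullet,t)$ the $[m]$-category $\mathcal H=\mathcal E\star\mathcal C$.

We check admissibility. Each $\bar{\mathcal H}_{ij}(x,-)$ is representable, or a level of a cartesian module, or comes from $\sigma_0$. So it is perfect. For $i<j<l$, the map $\bar\mu_{ijl}$ is a quasi-isomorphism in each of the three possible cases:

* if $j\le t$, by (F2), since $\bar{\mathcal H}_{ij}(x,-)$ is representable;
* if $i\le t<j$, by the cartesian condition;
* if $t<i$, by the admissibility of $\sigma_0$.

The data of $\mathcal H$ on a string depend only on the part of $(\sigma_\bullet,t)$ indexed by its levels. The assignment therefore commutes with simplicial operators. It restricts to $\iota\Gamma$ for $t=m$ and to $p$ for $t=-1$. Its component at $\sigma$ is the bimodule $(M,y)\mapsto M(y)$ between $\Gamma\sigma$ and the initial vertex of $\sigma$. This is an equivalence by Lemma 4, (F3) and Proposition 2.

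*Step 2: there is a natural transformation $p'\Rightarrow\Gamma\iota_*$ with components in $W_R$.*

Let $\mathcal B$ be the cograph of $\mathcal A_0\to\dots\to\mathcal A_n$. Send $x\in\mathcal A_0$ to the premodule $\mathcal B(x,-)$. It belongs to $\Gamma\mathcal B$, since its reduction is cartesian and its values are Hom modules of the $\mathcal A_j$. Send a morphism $a$ to the comodule map with sole component $b_2(sa,-)$.

The cdg identities in $\mathcal B$ say that this preserves units, products, differentials and curvature. The resulting strict functor $\mathcal A_0\to\Gamma\mathcal B$ lies in $W_R$ by Lemma 4 and (F2). It is natural, because $\theta^*\mathcal B(x,-)$ is exactly the premodule represented by $F_{0,\theta(0)}x$, and likewise for morphisms.

*Step 3: conclusion.*

Let $\ell:N\mathrm{Cdg}(R)\to\mathbf{Mor}(R)$ be the localization, and write $\iota\simeq\alpha\ell$. By Lemma 4 and Joyal's theorem, $\ell\Gamma\simeq\gamma p$ for some $\gamma:S(R)\to\mathbf{Mor}(R)$. Steps 1 and 2 give
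$$\alpha\gamma p\simeq\iota\Gamma\simeq p,\qquad \gamma\alpha\ell p'\simeq\gamma p\iota_*\simeq\ell\Gamma\iota_*\simeq\ell p'.$$
Precomposition with a localization is fully faithful. Hence $\alpha\gamma\simeq\mathrm{id}$ and $\gamma\alpha\simeq\mathrm{id}$. ∎

## 5. Proof of Theorem B

By Theorem 3, the mapping space is the Kan complex $H=\operatorname{Hom}^L_{S(R)}(\mathcal A,\mathcal B)$ of [Lu2, §1.2.2]. Its $n$-simplices are the $A_\infty$-bimodules $X$ over $(\mathcal A,\mathcal B\langle n\rangle)$ such that each $\bar X_i$ is right perfect and each $\bar X_i\boxtimes\bar{\mathcal B}\to\bar X_j$ is a quasi-isomorphism.

A chain $Y_0\to\dots\to Y_n$ in $\mathcal M=\mathcal M(\mathcal A,\mathcal B)$ is a strict bimodule of this kind. This defines $\kappa:N\mathcal M\to H$. We show that $\kappa$ is a weak equivalence.

Let $q:\mathcal B\langle n\rangle\to\mathcal B$ forget levels. For $X\in H_n$ put
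$$GX=\mathcal A\boxtimes X\boxtimes\mathcal B(q-,-)=\mathcal A\otimes T\mathcal A\otimes X\otimes T(\mathcal B\langle n\rangle)\otimes\mathcal B.\tag{4}$$
The outer factors are strict, so $GX$ is a cdg bimodule. It is free as a graded bimodule.

Closed strict maps $GX\to Y$ correspond to $A_\infty$-morphisms $X\to q^*Y$. Indeed, both are linear maps $T\mathcal A\otimes X\otimes T(\mathcal B\langle n\rangle)\to Y$ satisfying the same equation. This is the usual twisted tensor adjunction; compare [Po, §6]. Let $\eta:X\to q^*GX$ be its unit.

Each $\bar\eta_j:\bar X_j\to\overline{GX}$ is a quasi-isomorphism. For $j=n$, the left module $\mathcal B(q-,y)$ is represented by the copy of $y$ at level $n$. So (F2) gives a quasi-isomorphism $\overline{GX}\to\bar X_n$, which is left inverse to $\bar\eta_n$ on cohomology. For $j<n$, the copy of $1_y$ from level $j$ to level $n$ acts invertibly on $H(\bar X)$, and $H(\bar\eta)$ commutes with this action.

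It follows that $G$ is a functor $\Delta/H\to\mathcal M$. Consider
$$N(\Delta/N\mathcal M)\xrightarrow{\kappa_*}N(\Delta/H)\xrightarrow{G}N\mathcal M\xrightarrow{\kappa}H.$$
Last vertex maps are weak equivalences. By two-out-of-six, it suffices to show that $G\kappa_*$ and $\kappa G$ are homotopic to last vertex maps.

For $G\kappa_*$, the maps $Y_i\to Y_n$ give by adjunction a natural map $G\kappa(Y_\bullet)\to Y_n$. It lies in $\mathcal M$, because its composite with $\eta_n$ is the identity.

For $\kappa G$, take a chain $X^0\to\dots\to X^m$ in $\Delta/H$. Let $X'\in H_m$ be its image under the last vertex map, and put $Y=\kappa(GX^0\to\dots\to GX^m)$. A word of $X'$ ending at level $j$ is canonically a word of $X^j$. Applying $\eta_{X^j}$ to it defines, by naturality of $\eta$, a morphism $\Phi:X'\to Y$. Its reduction is a quasi-isomorphism.

For a cut $t$, define $Z$ to be $X'$ in levels $\le t$ and $Y$ in levels $>t$. It remains to define the operations on words whose bimodule letter has level $\le t$ and which end above $t$. Write such a word as $w\otimes u$, where $u$ begins with the letter crossing the cut. Regard $\Phi$ as a bicomodule map and set
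$$b^Z(w\otimes u)=b^Y(\Phi(w)\otimes u).$$
Because $\Phi$ is closed and commutes with both coactions, the bimodule relation for $Z$ on $w\otimes u$ is the relation for $Y$ on $\Phi(w)\otimes u$. Since $\bar\Phi$ is a quasi-isomorphism, $Z\in H_m$. The construction commutes with simplicial operators and is the required homotopy.

The statement about equivalences is Proposition 2(2). ∎

## 6. Proof of Theorem A

Let $F(R)$ be the strict fibre of $S^\circ(R)\to S^\circ(k)$ over $A$. By Theorem 3 and Proposition 2, it is a Kan complex naturally equivalent to $\mathbf{cDef}_A(R)$. Its $n$-simplices are the lifts of the $A_\infty$-structure of $A\langle n\rangle$ to $R$.

Let $L_n\subset\mathfrak g_n$ consist of the cochains vanishing on $\partial\Delta^n$, so that $L_0=\mathfrak g_0$. For $n\ge1$, let $N_n\subset\mathfrak g_n$ consist of those vanishing on $\Lambda^n_0$. Each $N_n$ is acyclic by Lemma 1.

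### Part 1

For a $k$-algebra $R$, the identities (1) give $F(R)=\mathrm{MC}(\mathfrak m\otimes\mathfrak g_\bullet)$.

Assume characteristic zero. To compare with the space of [Hi], form the bisimplicial set
$$Y_{p,q}=\mathrm{MC}(\mathfrak m\otimes\Omega_p\otimes\mathfrak g_q).$$
We claim that restriction to the vertex $0$ gives trivial fibrations $Y_{p,\bullet}\to Y_{0,\bullet}$ and $Y_{\bullet,q}\to Y_{\bullet,0}$.

A boundary lifting problem asks to lift a Maurer–Cartan element along a surjection of dg Lie algebras. The kernels in the two cases are
$$\mathfrak m\otimes\ker(\Omega_p\to k)\otimes L_q,\qquad \mathfrak m\otimes\ker\big(\Omega_p\to\Omega(\partial\Delta^p)\big)\otimes\ker(\mathfrak g_q\to\mathfrak g_0).$$
The complex $\ker(\Omega_p\to k)$ is acyclic. So is $\ker(\mathfrak g_q\to\mathfrak g_0)$: building $\Delta^q$ from the vertex $0$ by filling $0$-horns exhibits it as a finite extension of complexes $N_r$.

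Filtering either kernel by powers of $\mathfrak m$ therefore gives central acyclic quotients. Maurer–Cartan elements lift across each step, as in Proposition 2(1). This proves the claim.

The degeneracy maps $Y_{0,\bullet}\to Y_{p,\bullet}$ and $Y_{\bullet,0}\to Y_{\bullet,q}$ are sections of these trivial fibrations. Hence they induce natural weak equivalences
$$Y_{0,\bullet}\to\operatorname{diag}Y\leftarrow Y_{\bullet,0}.$$

### Part 2

Clearly $F(k)$ is a point. A simplex of $F(R)$ is a family of structure constants satisfying equations, so $F$ preserves pullbacks of bases strictly. It sends surjections to Kan fibrations. This proves the pullback axiom.

It remains to prove invariance under quasi-isomorphisms. For $R\in\mathrm{Art}_k$ put
$$P_nR=R/(R^{<-n}\oplus dR^{-n-1}).$$
Then $P_0R=H^0R$, and $P_nR=R$ for large $n$. For $n\ge1$, the subspace $H^{-n}R\subset P_nR$ is a dg ideal. Let $Q_nR$ be the quotient.

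The kernel $J$ of $Q_nR\to P_{n-1}R$ lies in degrees $-n$ and $-n+1$, and its differential is an $R^0$-linear isomorphism between them. Put $\mathfrak n=\mathfrak m\cap R^0$. Then each $\mathfrak n^jJ$ is acyclic. Also $\mathfrak m\,\mathfrak n^jJ\subset\mathfrak n^{j+1}J$. The only nontrivial case is multiplication by $a\in R^{-1}$, and there $a\,dx=(da)x$ for $x\in J^{-n}$, since $ax=0$.

Thus $Q_nR\to P_{n-1}R$ is a composite of small surjections with acyclic kernels. By Proposition 2, $F(Q_nR)\simeq F(P_{n-1}R)$.

Now let $R\to R'$ be a quasi-isomorphism. We show by induction that $F(P_nR)\to F(P_nR')$ is an equivalence. For $n=0$ it is an isomorphism. The statement for $n-1$ gives $F(Q_nR)\simeq F(Q_nR')$. Since $H^{-n}R\cong H^{-n}R'$, we have
$$P_nR=Q_nR\times_{Q_nR'}P_nR'.$$
The pullback axiom now gives the statement for $n$.

### Part 3

Lift a vertex $b\in F(R)$ to a prestructure $b'$ over $R'$. By (1), the class of $b'\circ b'$ in $H^2(I\otimes\mathfrak g_0)=H^3(I\otimes C(A))$ is independent of the lift. It vanishes exactly when $b$ lifts to $F(R')$.

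After choosing a lift, the fibre of the Kan fibration $F(R')\to F(R)$ is the simplicial vector space $Z^1(I\otimes\mathfrak g_\bullet)$. There are exact sequences
$$0\to L_{i+1}\to N_{i+1}\xrightarrow{d_0}L_i\to0$$
with acyclic middle term. The Moore complex therefore gives
$$\pi_i=\frac{Z^1(I\otimes L_i)}{d_0Z^1(I\otimes N_{i+1})}=H^1(I\otimes L_i)\cong H^{1-i}(I\otimes L_0)=H^{2-i}(I\otimes C(A)).$$

### Part 4

*Gauge classes.* An element $\phi\in(\mathfrak m\otimes\mathfrak g_n)^0$ defines a coalgebra automorphism with components $\mathrm{id}+\phi$. Arity zero is allowed, and all sums are finite because $\mathfrak m$ is nilpotent. These are the gauge transformations. They act on structures by conjugation, compatibly with faces. If $\phi\in\mathfrak m^j\otimes\mathfrak g_n$, conjugation changes $b$ by $[b,\phi]$ modulo $\mathfrak m^{j+1}$.

Suppose that $\phi$ carries $b'$ to $b$. Place $\phi$ at level $0$ of $\mathfrak g_1$, extend by zero, and conjugate the degenerate edge $e'$ on $b'$. The result is an edge from $b$ to $b'$.

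Conversely, let $e$ be an edge from $b$ to $b'$. Then $e-e'\in\mathfrak m\otimes K_1$. If $e-e'\in\mathfrak m^j\otimes K_1$, its image in $(\mathfrak m^j/\mathfrak m^{j+1})\otimes K_1$ is a cocycle, hence a coboundary by Lemma 1. Conjugating $e$ by a suitable element of $\mathfrak m^j\otimes K_1$ therefore increases $j$. After finitely many steps we reach $e'$. Restriction to level $0$ shows that $b$ and $b'$ are gauge equivalent.

*Lehmann's set.* Let $A$ be a dg algebra. The definition in [Le], over $R$, considers pairs $(B,X)$, where $B\in\mathrm{Cdg}(R)$ is an algebra and $X$ is a Morita dg $\bar B$-$A$-bimodule. It declares $(B,X)\sim(C,Y)$ if there is a cdg $B$-$C$-bimodule $Z$, graded free on each side, such that $\bar Z$ is a cofibrant bimodule and $\bar Z\otimes_{\bar C}Y\cong X$ in the derived category.

The slice $S^\circ(k)_{/A}$ is a contractible Kan complex. Hence $F(R)$ is equivalent to the Kan complex
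$$P=S^\circ(R)\times_{S^\circ(k)}S^\circ(k)_{/A}.$$
Each pair $(B,X)$ is a vertex of $P$. By (F1), two vertices $(B,X)$ and $(C,Y)$ lie in the same component exactly when there is an $A_\infty$-bimodule $Z$ over $R$ with $\bar Z\boxtimes Y$ quasi-isomorphic to $X$.

Lehmann's relation implies this. Conversely, given such a $Z$, replace it by $GZ$ from (4). This is a cdg bimodule, graded free on each side. Its reduction is quasi-isomorphic to $\bar Z$, and is cofibrant by the filtration by word length. So the two relations agree.

Every component contains a pair of this kind. Given a vertex $\mathcal C\in F(R)$, let $B$ be the endomorphism cdg algebra of $\mathcal C$ regarded as a premodule over itself. The join $B\star\mathcal C$ is an edge of $S^\circ(R)$ by (F3). If $X$ is its reduced bimodule, then $(B,GX)$ lies in the component of $\mathcal C$.

Finally, let $R=k[\varepsilon]$. Lift the edge $X$ to an edge of $S^\circ(R)$ starting at $B$. It ends at a vertex of $F(R)$ given by a Hochschild cocycle $\xi$, and $(B,X)$ corresponds to $[\xi]$. The lifted edge is a cocycle on the arrow category of $X$, restricting to the cocycle of $B$ and to $\xi$. By the definition of $\nu$, this means $\nu(B,X)=[\xi]$. ∎

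**Example.** Let $A=k$, and let $R$ be concentrated in degree zero. Only $b_2$ can be nonzero, and an $n$-simplex of $F(R)$ is a multiplicative $2$-cocycle on $\Delta^n$ with values in $1+\mathfrak m$. Thus $\mathbf{cDef}_k(R)\simeq K(1+\mathfrak m,2)$ in every characteristic.

## 7. Proof of Theorem C

Let $\mathrm{Dg}(R)\subset\mathrm{Cdg}(R)$ consist of the uncurved categories with h-projective Hom complexes. Every dg $R$-category has a functorial cellular resolution in $\mathrm{Dg}(R)$. On $\mathrm{Dg}(R)$, reduction computes derived reduction. Derived reduction of modules is conservative because $\mathfrak m$ is nilpotent, so $W_R$ restricts to the usual Morita equivalences. Thus $\mathbf{Mor}^u(R)=\mathrm{Dg}(R)[W_R^{-1}]$, which defines the functor in the theorem.

We need three observations. Fix a semifree resolution $Q\to k$ over $R$.

**(a)** *A closed map of graded-free dg $R$-modules whose reduction is a quasi-isomorphism is a homotopy equivalence.*

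Lift a contraction of the reduced cone to a map $h$. Then $dh+hd$ is the identity modulo $\mathfrak m$, hence invertible. So the cone is contractible.

**(b)** *A graded-free dg module $U$ is h-projective if $U\otimes_RQ\to\bar U$ is a quasi-isomorphism.*

Under this hypothesis a semifree resolution of $U$ reduces to a quasi-isomorphism, and (a) applies.

**(c)** *Let $\mathcal C$ have $b_0=0$ and h-projective Hom complexes. Let $M,N$ be premodules with zero curvature and h-projective values, with $\bar M$ perfect. Then $\operatorname{Hom}(M,N)$ is h-projective.*

Consider the maps
$$\operatorname{Hom}(M,N)\otimes Q\to\operatorname{Hom}(M,N\otimes Q)\to\operatorname{Hom}(\bar M,\bar N).$$
The reduction of the first is a quasi-isomorphism by (F2) and the perfectness of $\bar M$, so (a) applies. For the second, use the complete filtration by word length. On its graded pieces, the map is obtained by applying Hom from h-projective complexes to the quasi-isomorphisms $N(y)\otimes Q\to\bar N(y)$. So it is a quasi-isomorphism. Now apply (b).

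Let $S^u\subset S(R)$ consist of the simplices with $b_0=0$ and h-projective Hom complexes. Membership depends only on vertices and edges.

Suppose that the edges $01$ and $12$ of a triangle lie in $S^u$. Their bar product has h-projective values, by the increasing filtration by word length. Applying (a) to $\mu_{012}$ shows that the edge $02$ lies in $S^u$. Thus $S^u$ is a subcategory of $S(R)$, and its mapping spaces are unions of components.

Suppose instead that the edges $02$ and $12$ lie in $S^u$, and that $12$ is Morita. The action map (3), formed over $R$, reduces to a quasi-isomorphism, and its target is h-projective by (c). So the edge $01$ lies in $S^u$ by (a). Hence Morita edges of $S^u$ are invertible in $S^u$.

For a simplex $\mathcal B$ of $S^u$, let $\Gamma^u\mathcal B\subset\Gamma\mathcal B$ consist of the premodules with zero curvature and h-projective values. Cartesian modules are perfect by the proof of Lemma 4, so $\Gamma^u\mathcal B\in\mathrm{Dg}(R)$ by (c).

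Lemma 4 holds for $\Gamma^u$ once we find models of the representables $h_x$, $x\in O_0$, that satisfy the size condition. In $\bar h_x(y)$, choose a basis of a complement to the cycles, and lift it to elements $u\in h_x(y)$. The elements $u$ and $du$ span a contractible submodule that is a graded direct summand. The quotient is homotopy equivalent to $h_x(y)$ and is graded free of rank $\dim H(\bar h_x(y))$. Homotopy transfer of the uncurved module structure to these quotients gives the required model.

Steps 1–3 in the proof of Theorem 3 now apply with $\mathrm{Dg}(R)$, $S^u$ and $\Gamma^u$. The joins in Step 1 lie in $S^u$, and the representables in Step 2 lie in $\Gamma^u$. Thus $\iota$ induces $\mathbf{Mor}^u(R)\simeq S^u$, which proves the first assertion.

It follows that $\mathbf{Mor}^u(R)^\simeq\to\mathbf{Mor}(R)^\simeq$ has discrete homotopy fibres. Since $\mathbf{Mor}^u(k)=\mathbf{Mor}(k)$, the map $\mathbf{Def}_A(R)\to\mathbf{cDef}_A(R)$ is a homotopy pullback of this map. So it also has discrete homotopy fibres, which is the second assertion. ∎
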